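\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\Hor}{\mathcal{H}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\lb}{\langle}
\newcommand{\rb}{\rangle}
\newcommand{\Iso}{\operatorname{Iso}}

\begin{document}

\title{Riemannian Foliations of Hyperbolic Space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the Riemannian foliations of real hyperbolic space in every dimension and codimension. Each one is obtained by exponentiating an explicit family of normal fields along a leaf with principal curvatures in $[-1,1]$. The dual leaves are totally geodesic, and the foliation is homogeneous on each of them. The leaf space is $\Hy^m/G$, where $G$ is trivial, a loxodromic one-parameter group, or an abelian group of screw motions of horospheres. With one exception, the quotient map is a flat submersion onto $\Hy^m$ followed by the projection to $\Hy^m/G$. We construct examples in $\Hy^5$ which show that the exception occurs.
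\end{abstract}

\maketitle

%---------------------------------------------------------------------------------
\section{Introduction}

A smooth foliation of a Riemannian manifold is called \emph{Riemannian} if a geodesic which is perpendicular to one leaf is perpendicular to every leaf it meets. The first spaces on which one would like to know all such foliations are the simply connected space forms. For round spheres, the classification was carried out in~\cite{GG2},\cite{W1},\cite{LW}, and it was recently extended to the projective spaces in~\cite{RSW}. For Euclidean space, it was carried out in~\cite{GW1},\cite{GW2},\cite{FGLT},\cite{SW}: the leaves are always the orbits of a group of screw motions.

The purpose of this paper is to settle the remaining case, hyperbolic space $\Hy^n$. Gromoll and Grove proved that a one-dimensional Riemannian foliation in constant curvature is homogeneous or \emph{flat}, meaning that the horizontal distribution is integrable~\cite{GG1}; see also~\cite{BW}. Low-dimensional foliations of space forms are studied in~\cite{GG2} and~\cite[Chapter 4]{GW3}, and isoparametric and homogeneous submanifolds of $\Hy^n$ in~\cite{Wu} and~\cite{DO}. For a general Riemannian foliation of $\Hy^n$, some leaf is closed by~\cite{FGLT}, and Question 1.9 of that paper asks whether in nonpositive curvature the foliation must come from a Riemannian submersion.

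There can be no finite list, since every complete hypersurface of $\Hy^n$ with principal curvatures in $[-1,1]$ is a leaf of a Riemannian foliation. The answer is expressed through the following generalization of such hypersurfaces:

\begin{definition}\label{D:core}
A \emph{type} consists of $l\geq 0$ commuting, linearly independent, skew-symmetric endomorphisms $J_1,\dots,J_l$ of $\R^q$ and a vector $\nu$ in their common kernel, such that either $|\nu|=1$, or $\nu=0$ and $l\leq 1$.

A \emph{core} of this type is a complete connected immersed submanifold $L$ of $\Hy^n$ of codimension $q$, together with orthonormal tangent fields $T_1,\dots,T_l$ and an isometric trivialization of the normal bundle (so that each $X\in\R^q$ is a normal field), such that for all tangent vectors $v$,
$$|h(v,v)|\leq|v|^2,\qquad h(T_i,v)=\theta^i(v)\,\nu,\qquad \nabla^\perp_vX=\sum_i\theta^i(v)J_iX.$$
Here $h$ is the second fundamental form and $\theta^i=\lb T_i,\cdot\rb$.
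\end{definition}

\begin{theorem}\label{classify}
For every core $L$, the normal exponential map $L\times\R^q\to\Hy^n$ is a diffeomorphism, and the images of the sets $L\times\{X\}$ are the leaves of a Riemannian foliation. Conversely, every Riemannian foliation of $\Hy^n$ of codimension $0<q<n$ arises in this way.
\end{theorem}

Each type has a homogeneous model. Let $m=l+q$, and write Minkowski space as $\R^{m,1}=\R e_0\oplus\R^l\oplus\R^q$, with $e_0\in\Hy^m$ and with $e_1,\dots,e_l$ the standard basis of $\R^l$. The formulas
\begin{equation}\label{Z}
Z_ie_0=e_i,\qquad Z_ie_j=\delta_{ij}(e_0+\nu),\qquad Z_iX=J_iX-\lb\nu,X\rb e_i
\end{equation}
define commuting elements of $\mathfrak{so}(m,1)$. Let $G$ be the group which they generate. It is trivial if $l=0$ and loxodromic if $l=1$ and $\nu=0$. Otherwise it acts by screw motions on the horospheres centered at $e_0+\nu$.

Following Wilking~\cite{W2}, the \emph{dual leaf} through a point is the set of points which can be reached from it along horizontal curves.

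\begin{theorem}\label{dual}
Let $\F$ be the foliation of $\Hy^n$ defined by a core, and let $G$ be the group of its type. Then $G\cong\R^l$ acts freely and properly on $\Hy^m$. The dual leaves of $\F$ are totally geodesic copies of $\Hy^m$, and on each of them the leaves of $\F$ cut out the orbits of $G$. The leaves of $\F$ are the fibers of a Riemannian submersion $\Hy^n\to\Hy^m/G$.
\end{theorem}

Thus the leaves have infinite-dimensional moduli, while the leaf spaces depend on finitely many parameters. In particular, we answer the question from~\cite{FGLT} in constant negative curvature, and we obtain homogeneity without any restriction on the dimension of the leaves:

\begin{cor}
Every Riemannian foliation of $\Hy^n$ is given by a Riemannian submersion onto one of the spaces $\Hy^m/G$. If the holonomy group acts transitively on the fibers, or if the values of the O'Neill tensor span the vertical space at one point, then $m=n$ and the foliation is homogeneous.
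\end{cor}

The flat foliations are those with $l=0$. The next result says that nearly all of the others are compositions of a flat one and a homogeneous one.

\begin{theorem}\label{factor}
Unless $l=1$, $\nu=0$ and $J_1$ has rank two, the submersion of Theorem~\ref{dual} factors as $\Hy^n\to\Hy^m\to\Hy^m/G$, where the first map is a flat Riemannian submersion.
\end{theorem}

The excluded case contains foliations of a different kind:

\begin{prop}\label{exotic}
For every loxodromic one-parameter group $G$ of isometries of $\Hy^3$ with nontrivial rotation, there is a Riemannian submersion $\Hy^5\to\Hy^3/G$ whose foliation is not the pull-back of any homogeneous foliation by a flat Riemannian submersion.
\end{prop}

The main difficulty is to find a core, because the soul construction used in the Euclidean case is not available. Our substitute exploits the fact that a dual leaf is ruled in many ways: each horizontal geodesic lies in a one-parameter family of totally geodesic subspaces, all contained in the dual leaf. Moving along the rulings shows that dual leaves are algebraic (Section~\ref{S:alg}). A recurrence argument, in the spirit of the proof of the Borel density theorem in~\cite{Zi}, then produces a limit of the foliation in which a holonomy orbit stays in a horoball or near a geodesic (Section~\ref{S:rec}). The rulings also yield a maximum principle (Section~\ref{S:max}), which we use in Section~\ref{S:class} to locate the core. The Euclidean classification is needed only in that last step.

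%---------------------------------------------------------------------------------
\section{The geometry of Riemannian foliations of hyperbolic space}\label{S:geom}

In this section, we fix notation and record the quantities which are constant along a leaf. For background, see~\cite{GW3} and~\cite{Mo}. Let $\C\subset\R^{n,1}$ be the cone of future timelike vectors, let $\Hy^n=\{p\in\C:\lb p,p\rb=-1\}$, and let $\Iso\subset O(n,1)$ be its isometry group. We write $\partial$ for the ordinary derivative in $\R^{n,1}$.

First let $L$ be any immersed submanifold of $\Hy^n$ with an isometric trivialization of its normal bundle. For $X\in\R^q$, write the tangential and normal parts of its derivative as
\begin{equation}\label{dX}
\partial_vX=-S_Xv-A_X^*v.
\end{equation}
Here $S_X$ is the shape operator, and the second term defines $A_X:\R^q\to TL$. Up to a radial reparameterization, the normal exponential map is
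$$\Phi(p,X)=\frac{p+X(p)}{\sqrt{1-|X|^2}},\qquad |X|<1.$$
It is a local diffeomorphism wherever $1-S_X$ is invertible. There, for fixed $Y\in\R^q$, we may regard $y=\lb X,Y\rb$ as a local function on $\Hy^n$, and
\begin{equation}\label{cometric}
|\nabla y|^2=(1-|X|^2)\left(|Y|^2-\lb X,Y\rb^2+|(1-S_X)^{-1}A_XY|^2\right).
\end{equation}
To see this, extend $y$ to be constant on rays of $\C$. Its gradient at $p+X$ is $\lb X,Y\rb p+Y+(1-S_X)^{-1}A_XY$, as one checks by pairing with $p+X$, with $\partial_v(p+X)$ and with normal vectors. The local foliation by the sets $\Phi(L\times\{X\})$ is Riemannian exactly when the right side of Equation~\ref{cometric} is independent of $p$.

Now let $\F$ be a Riemannian foliation of $\Hy^n$, with horizontal and vertical spaces $\Hor_p$ and $\V_p$. Let $E_p=\R p\oplus\Hor_p$, and let $P(p)$ be the orthogonal projection of $\R^{n,1}$ onto $E_p$. We extend $\V$, $E$ and $P$ to be constant on rays of $\C$. We call $E_p\cap\Hy^n=\exp(\Hor_p)$ the \emph{horizontal plane} at $p$.

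The universal cover $\tilde L$ of a leaf is complete, and we always trivialize its normal bundle by basic fields. Then $A$ is the O'Neill tensor, so $A_XY=-A_YX$. For basic $X$, the holonomy map $p\mapsto\exp X(p)$ immerses $\tilde L$ into a leaf. Therefore, when $\mu>|X|$, the map
\begin{equation}\label{vert}
\V_p\to\V_{\mu p+X},\qquad v\mapsto(\mu-S_X)v-A_X^*v
\end{equation}
is an isomorphism. Taking orthogonal complements,
\begin{equation}\label{ruling}
E_{\mu p+X}=\R p\oplus\{Y+w:\ Y\in\Hor_p,\ w\in\V_p,\ (\mu-S_X)w=A_XY\}.
\end{equation}
These are the rulings mentioned in the introduction. Define
$$W_X=\operatorname{span}\{S_X^rA_XY:\ r\geq0,\ Y\in\R^q\},$$
and let $U_X$ be its orthogonal complement in the vertical space. The first part of the next lemma goes back to Gromoll and Grove~\cite{GG2}.

\begin{lem}\label{const}
\begin{enumerate}
\item The functions $\lb S_X^rA_XY,A_XY'\rb$ are constant on $\tilde L$. Hence so are the dimension of $W_X$ and the eigenvalues of $S_X$ on $W_X$.
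\item The eigenvalues of $S_X$ on $U_X$ lie in $[-|X|,|X|]$.
\item The local quotients of $\F$ are real analytic Riemannian manifolds.
\end{enumerate}
\end{lem}

\begin{proof}
By Equation~\ref{cometric}, the series $\sum_r(r+1)\lb S_X^rA_XY,A_XY\rb$ is locally constant for small $X$. Separating the degrees in $X$ and polarizing in $Y$ gives (1). Since $A_X^*$ vanishes on $U_X$, part (2) follows from the injectivity of the map~\ref{vert} for $\pm X$. Equation~\ref{cometric} shows that the quotient metric is analytic in the coordinates $X$. These charts are compatible, because isometries between analytic metrics are analytic.
\end{proof}

%---------------------------------------------------------------------------------
\section{Cores determine Riemannian foliations}

In this section, we prove the first half of Theorem~\ref{classify} and Theorem~\ref{dual}. We then show that a core can be recognized at a single point.

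Let $L$ be a core, let $o\in\Hy^n$, and consider $y=-\lb o,\cdot\rb=\cosh d(o,\cdot)$ on $L$. For a unit tangent vector $v$,
$$\operatorname{Hess}y(v,v)=y-\lb o,h(v,v)\rb\geq y-\sqrt{y^2-1}>0.$$
If $o\in L$, this strictly convex function has a critical point, so it is proper. Thus $L$ is properly immersed. Then $y$ is proper for every $o$, and has exactly one critical point. This says that $\Phi$ is bijective, and it is a local diffeomorphism since $\|S_X\|\leq|X|<1$. Finally, $A_XY=-\sum\lb J_iX,Y\rb T_i$ and $S_XT_i=\lb\nu,X\rb T_i$, so the right side of Equation~\ref{cometric} depends only on $X$, $Y$ and the type. This proves the first half of Theorem~\ref{classify}.

\begin{proof}[Proof of Theorem~\ref{dual}]
Define $C_iv=\nabla_vT_i$ (using the connection of $L$) and $\omega_i=C_i-C_i^*$, so that $d\theta^i(v,v')=\lb\omega_iv,v'\rb$. Since the $J_i$ commute, the Ricci equation of $L$ reads
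\begin{equation}\label{ricci}
[S_X,S_Y]=\sum_i\lb J_iX,Y\rb\,\omega_i.
\end{equation}
The $J_i$ are linearly independent, so each $\omega_i$ is a linear combination of commutators of shape operators. Hence $\omega_iT_j=0$, which means $\lb\nabla_{T_j}T_i,v\rb=\lb\nabla_vT_i,T_j\rb$. In particular, $a=\nabla_{T_i}T_j$ is skew in $i,j$. For $i\neq j$, the sectional curvature of $L$ on $\operatorname{span}\{T_i,T_j\}$ is therefore
$$-\lb\nabla_{T_j}a,T_i\rb-2\lb\nabla_aT_j,T_i\rb=-3|a|^2.$$
By the Gauss equation it also equals $|\nu|^2-1$, which vanishes when $l\geq2$. Thus $\nabla_{T_i}T_j=0$ for all $i,j$, and the $T_i$ generate an action of $\R^l$ on $L$.

Let $F_p:\R^{m,1}\to\R^{n,1}$ be the linear isometry sending $e_0,e_i,X$ to $p,T_i(p),X(p)$. Comparing Definition~\ref{D:core} with Equation~\ref{Z} gives $\partial_{T_i}F=FZ_i$, so
$$F_{t\cdot p}=F_p\circ\exp\Big(\sum t_iZ_i\Big)\qquad\text{for }t\in\R^l.$$
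The map $t\mapsto\exp(\sum t_iZ_i)e_0$ is itself a core of the same type in $\Hy^m$. Its normal exponential map is an equivariant diffeomorphism, so $G\cong\R^l$ acts freely and properly. It follows that $F_p(\Hy^m)$ is the exponential image of $(\R^l\cdot p)\times\R^q$, and that the leaves of $\F$ meet it in the images of the $G$-orbits. Equation~\ref{cometric} is the same for both cores, so the leaf space of $\F$ is isometric to $\Hy^m/G$.

By Equation~\ref{ruling}, $F_p$ carries the horizontal distribution of $\Hy^m\to\Hy^m/G$ onto that of $\F$. The former is a principal connection, whose curvature at $e_0$ spans the Lie algebra of $G$ because the $J_i$ are independent. By the Ambrose--Singer theorem its holonomy group is $G$, so $F_p(\Hy^m)$ is a dual leaf.
\end{proof}

\begin{lem}\label{point}
Let $\F$ be a Riemannian foliation of $\Hy^n$. Suppose that at one point $p$ there is a type on $\Hor_p\cong\R^q$ such that for all $X,Y\in\Hor_p$,
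$$|A_XY|^2=\sum_i\lb J_iX,Y\rb^2\qquad\text{and}\qquad S_XA_XY=\lb\nu,X\rb A_XY.$$
Then $\F$ is defined by a core. In particular, this holds if $A$ vanishes at one point.
\end{lem}

\begin{proof}
By Lemma~\ref{const}, both equations hold everywhere on the universal cover $\tilde L$ of the leaf through $p$. Regard $A$ as a linear map on $\Lambda^2\R^q$, and define a surjection $\jmath:\Lambda^2\R^q\to\R^l$ by $\jmath(X\wedge Y)=(\lb J_iX,Y\rb)_i$. Then $|A\beta|=|\jmath\beta|$ for decomposable $\beta$.

Choose an orthonormal basis $x_1,y_1,x_2,y_2,\dots$ in which all $J_i$ are block diagonal. The wedge of two basis vectors from different blocks is killed by $\jmath$, and hence by $A$. Modulo such wedges, every $\beta$ is congruent to some $\sum c_rx_r\wedge y_r$, and thus to the decomposable element $(\sum x_r)\wedge(\sum c_ry_r)$. So $|A\beta|=|\jmath\beta|$ for all $\beta$. Therefore $A_XY=-\sum\lb J_iX,Y\rb T_i$ for unique smooth orthonormal fields $T_i$.

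For a dense set of $X$ the vectors $J_iX$ are independent, so $A_X$ maps onto the span of the $T_i$. It follows that $S_XT_i=\lb\nu,X\rb T_i$ for all $X$. Together with Lemma~\ref{const}(2), this gives $\|S_X\|\leq|X|$. Thus $\tilde L$ is a core, and the leaves of its foliation are tangent to $\V$.
\end{proof}

%---------------------------------------------------------------------------------
\section{Limits of a Riemannian foliation}

From here through Section~\ref{S:class}, we fix a Riemannian foliation $\F$ of $\Hy^n$ and a point $o\in\Hy^n$. In this section, we describe what one sees on travelling to infinity along a leaf.

The closures of the leaves are equidistant~\cite{Mo}. They form a proper metric space $B$, and the projection $\pi:\Hy^n\to B$ is $1$-Lipschitz. Any $p$ is joined to $\pi^{-1}(b)$ by a horizontal segment of length $d(\pi(p),b)$.

An isometry $g$ carries the pair $(P,\pi)$ to the corresponding pair for $g\F$. A \emph{limit} is a pair $\ff=(\bar P,\bar\pi)$ which is a locally uniform limit of pairs $g_j\cdot(P,\pi)$. It determines distributions $\bar E$, $\bar\Hor$ and $\bar\V$. A \emph{framed limit over $p$} is a triple $(\ff,\bar p,\iota)$ which is a limit of $g_j\cdot((P,\pi),p_j,\iota_j)$, where $p_j$ is joined to $p$ by a path in a leaf, and $\iota_j:\Hor_p\to\Hor_{p_j}$ is the transport by basic fields along this path. Thus $\iota:\Hor_p\to\bar\Hor_{\bar p}$ is a linear isometry. Both classes are $\Iso$-invariant and closed under convergence.

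\begin{lem}\label{limits}
\begin{enumerate}
\item In any limit, $\bar P$ is locally Lipschitz. The limits with a given value of $\bar\pi(o)$ form a compact set, as do the framed limits over $p$ with $\bar p=o$.
\item If $\ff$ is a limit and $\bar\pi(\bar p)=\pi(p)$, there is a framed limit $(\ff,\bar p,\iota)$ over $p$.
\item Let $(\ff,\bar p,\iota)$ be a framed limit over $p$. For $X\in\Hor_p$, let $c(t)=\exp(tX)$ and $\bar c(t)=\exp(t\iota X)$. For each $t$, there is a framed limit $(\ff,\bar c(t),\iota_t)$ over $c(t)$ with $\iota_tc'(t)=\bar c\,'(t)$. In particular, $\bar c$ is horizontal and $\bar\pi\circ\bar c=\pi\circ c$.
\end{enumerate}
\end{lem}

\begin{proof}
All leaves over a bounded subset of $B$ meet a fixed compact set. By Lemma~\ref{const}, the tensors $S$ and $A$ are uniformly bounded on these leaves. They control the derivative of $P$, so (1) follows from the Arzel\`a--Ascoli theorem. In (2), the distance from $g_j^{-1}\bar p$ to the leaf through $p$ tends to zero. We may therefore choose $p_j$ in this leaf with $g_jp_j\to\bar p$, and pass to a subsequence. Part (3) holds before taking the limit, since the velocities of the geodesics $\exp(tX)$, with $X$ basic, form a basic field along the leaf which they reach.
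\end{proof}

For a limit $\ff$, let $D(\ff,x)$ denote the set of points joined to $x$ by a broken horizontal geodesic. We call these sets the dual leaves of $\ff$. By the lemma, they partition $\Hy^n$, and each $x$ is joined to $\bar\pi^{-1}(b)$ by a horizontal segment of length $d(\bar\pi(x),b)$. We do not claim that limits are smooth.

%---------------------------------------------------------------------------------
\section{Dual leaves are algebraic}\label{S:alg}

Holonomy Jacobi fields allow one to reconstruct a foliation along a horizontal geodesic from its tensors at the initial point (for totally geodesic fibers, compare~\cite[Proposition 4.1]{MT}). In this section, we iterate this reconstruction, which in $\Hy^n$ involves only rational operations.

Fix a limit $\ff$ and a dual leaf $D=D(\ff,x)$. For $t>0$ and $z_1,\dots,z_k\in\C$, define
$$x_0=tx,\qquad x_i=x_{i-1}+\bar P(x_{i-1})z_i,\qquad \Psi_k(t,z_1,\dots,z_k)=(x_k,\bar P(x_k)).$$
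The maps $\Psi_k$ are continuous, and depend continuously on $\ff$ and $x$. Their images increase with $k$, and their union is
$$\Gamma=\{(\xi,\bar P(\xi)):\xi\in\R_+D\}\subset\R^{n,1}\times\operatorname{End}(\R^{n,1}).$$
We call a continuous function on $\R_+\times\C^k$ \emph{rational} if it agrees with a rational function on a dense open set. A \emph{transverse Killing field} of $\F$ is a basic horizontal field $\zeta$ on $\Hy^n$ which projects to Killing fields of the local quotients. Its squared norm has the form $\kappa\circ\pi$, with $\kappa$ continuous on $B$.

\begin{lem}\label{rational}
The maps $\Psi_k$ are rational. So are the functions $\lb x_k,x_k\rb\,\kappa(\bar\pi(x_k))$, for $\kappa$ as above and $\bar\pi$ extended to be constant on rays.
\end{lem}

\begin{proof}
First consider $\F$ itself. Let $x\in\C$ and $\xi\in E_x\cap\C$. The isomorphism $\V_x\to\V_\xi$ in~\ref{vert} can be written as $v\mapsto(\partial_vP)\xi-(\partial_\xi P)v$. Hence $P(\xi)$ is a universal rational function of $\xi$ and the $1$-jet of $P$ at $x$. Extend $\zeta$ to be homogeneous of degree one on $\C$. Then
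$$\zeta(\xi)=P(\xi)\big((\partial_\zeta P)\xi+P\,\partial_\xi\zeta\big),$$
where the expression in parentheses is evaluated at $x$. Indeed, let $\phi_s$ be the flow of $\zeta$ and let $X$ be a unit horizontal vector. The horizontal geodesics with initial velocities $P\,d\phi_sX$ form a variation whose Jacobi field has horizontal part $\zeta$, and this Jacobi field is the expression in parentheses.

Now put $\xi=x+P(x)z$ and differentiate repeatedly in $x$. By the chain rule, the $r$-jet of $(P,\zeta)$ at $\xi$ is a universal rational function of $x$, $z$ and the $(r+1)$-jet of $(P,\zeta)$ at $x$, wherever the denominator is nonzero. The denominator is nonzero at $z=0$, where $x\mapsto\xi$ is the identity. By induction on $k$, and homogeneity in $(t,z)$, the functions in the lemma are rational, with degrees bounded in terms of $n$ and $k$.

The same bound applies to each $g_j\F$. So each scalar function in question is a pointwise limit of functions $\psi_j$ satisfying $Q_j\psi_j=R_j$, where $(Q_j,R_j)$ is a pair of polynomials of bounded degree and of norm one. In the limit, $Q\psi=R$ with $(Q,R)\neq0$, and therefore $Q\neq0$.
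\end{proof}

Let $\I$ be the ideal of real polynomials which vanish on $\Gamma$.

\begin{lem}\label{generic}
The ideal $\I$ is prime. There is a point $\bar p\in D$ such that $\Gamma$ coincides with the zero set of $\I$ near $(\bar p,\bar P(\bar p))$, and such that $D$ coincides near $\bar p$ with a smooth submanifold $N$ on which $\bar P$ is smooth.
\end{lem}

\begin{proof}
By Lemma~\ref{rational}, the Zariski closures of the images of the $\Psi_k$ are irreducible. They increase with $k$, so for large $k$ they all equal the zero set $\mathcal Y$ of $\I$. At a generic parameter, $\Psi_k$ is smooth of rank $\dim\mathcal Y$ and its value is a nonsingular point of $\mathcal Y$ (see~\cite[Sections 2.8 and 3.3]{BCR}). Near this value, $\Gamma=\mathcal Y$ is a smooth manifold. It lies in the graph of the locally Lipschitz map $\bar P$, so it projects diffeomorphically onto a submanifold of $\C$. This submanifold is an open piece of the cone $\R_+D$, and the lemma follows after rescaling.
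\end{proof}

The next result transfers information from $D$ back to $\F$. A \emph{horofunction} of $\F$ will mean a smooth positive function $u$ on $\Hy^n$, constant on leaves, such that $|\nabla u|=u$ and $(u\circ c)''=u\circ c$ for every unit-speed horizontal geodesic $c$.

\begin{prop}\label{transfer}
\begin{enumerate}
\item If the flow of $Z\in\mathfrak{so}(n,1)$ preserves $\I$, then there is a continuous function $\kappa$ on $B$ with $|\bar P(\xi)Z\xi|^2=\kappa(\bar\pi(\xi))$ for all $\xi\in D$.
\item If a nonzero null vector $\nn$ lies in $\bar E_\xi$ for all $\xi\in D$, then $\F$ has a horofunction.
\end{enumerate}
\end{prop}

\begin{proof}
Horizontal geodesics from $N$ stay in $D$, so $\bar\Hor\subset TN$. The leaves of $g_j\F$ through a point of $N$ have bounded second fundamental forms. Locally they subconverge to a $C^1$ integral manifold of $\bar\V$, on which $\bar\pi$ is constant, and which meets $N$ transversally. Therefore the smooth distribution $\bar\V\cap TN$ is integrable. The resulting foliation of $N$ is Riemannian by Lemma~\ref{limits}(3), and $\bar\pi$ is constant on its leaves.

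Choose a point $p$ and a framed limit $(\ff,\bar p,\iota)$ over it. Small discs in the horizontal planes at $p$ and $\bar p$ represent local quotients of $\F$ and of $N$. The map $\exp X\mapsto\exp\iota X$ between them is a limit of holonomy transformations. So it is an isometry of the quotient metrics, and it intertwines $\pi$ and $\bar\pi$.

In case (1), Lemma~\ref{generic} shows that the local flow of $Z$ preserves $N$ and $\bar P|_N$, so $Z$ descends to a Killing field of the local quotient. In case (2), we may take $\nn$ to be future pointing. The function $u=-\lb\nn,\cdot\rb$ has horizontal gradient on $N$, and it descends to a positive solution of $\operatorname{Hess}u=u\lb\cdot,\cdot\rb$ with $|\nabla u|=u$.

Killing fields, and solutions of this Hessian equation, correspond to parallel sections of linear connections which are analytic by Lemma~\ref{const}(3). Their germs therefore continue uniquely along all paths, as in Nomizu's theorem~\cite{No}. Since $\Hy^n$ is simply connected, we obtain a global transverse Killing field $\zeta$, or a global solution $u$ which is constant on leaves. In the second case, $|\nabla u|^2-u^2$ is constant and $(u,\nabla u)$ never vanishes, so $u$ is a horofunction.

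In the first case, write $|\zeta|^2=\kappa\circ\pi$. The function $|\bar P(\xi)Z\xi|^2+\lb\xi,\xi\rb\kappa(\bar\pi(\xi))$ vanishes on the cone over a neighborhood of $\bar p$ in $D$. For large $k$, its value at $x_k$ is a rational function of the parameters which vanishes on a nonempty open set. Hence it vanishes on all of $D$.
\end{proof}

%---------------------------------------------------------------------------------
\section{A limit with a confined holonomy orbit}\label{S:rec}

Let $\mathfrak X$ be the compact set of limits with $\bar\pi(o)=\pi(o)$. For $\ff\in\mathfrak X$, the holonomy orbit of $o$ is $O(\ff)=D(\ff,o)\cap\bar\pi^{-1}(\pi(o))$. The goal of this section is to prove:

\begin{prop}\label{confined}
There exists $\ff\in\mathfrak X$ such that $O(\ff)$ lies in a horoball or within a bounded distance of a geodesic.
\end{prop}

\begin{proof}
Call a subset of $\mathfrak X$ \emph{invariant} if, whenever it contains $\ff$, it contains $g\cdot\ff$ for every $g\in\Iso$ with $g^{-1}o\in O(\ff)$. By Zorn's lemma, there is a minimal nonempty closed invariant set $\mathfrak M$. Let $\I_d(\ff)$ be the space of polynomials of degree at most $d$ in the ideal associated to $D(\ff,o)$. For $g$ as above, $\I_d(g\cdot\ff)=g\cdot\I_d(\ff)$.

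If $\ff_i\to\ff$, the maps $\Psi_k$ converge, so any limit of elements of $\I_d(\ff_i)$ belongs to $\I_d(\ff)$. Thus $\dim\I_d$ is upper semicontinuous. It is constant on $\mathfrak M$ by minimality, and so $\I_d$ is a continuous map from $\mathfrak M$ to a Grassmannian.

Fix $\ff\in\mathfrak M$, and choose $d\geq1$ so that $\I_d(\ff)$ generates the whole ideal. Let $\mathcal O$ be the $\Iso$-orbit of $\I_d(\ff)$, and let $\Sigma$ be its stabilizer. The action is algebraic, so $\mathcal O$ is locally closed and homeomorphic to $\Iso/\Sigma$~\cite[Theorems 2.1.14 and 3.1.3]{Zi}. The preimages in $\mathfrak M$ of $\overline{\mathcal O}$ and of $\overline{\mathcal O}\setminus\mathcal O$ are closed and invariant. The first contains $\ff$ and the second does not. Hence $\I_d(\mathfrak M)$ is a compact subset of $\mathcal O$, and so it lies in $C\cdot\I_d(\ff)$ for some compact $C\subset\Iso$. It follows that
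\begin{equation}\label{cocompact}
O(\ff)\subset\Sigma\, C^{-1}o.
\end{equation}

Suppose first that the Lie algebra of $\Sigma$ contains no nonzero nilpotent matrix. Up to finite index, $\Sigma$ is an algebraic group. Its unipotent radical is then trivial, its semisimple part is compact, and the split part of its connected center has dimension at most one. So either $\Sigma$ is compact, or it contains a cocompact one-parameter group of transvections. By~\ref{cocompact}, $O(\ff)$ is within a bounded distance of a geodesic.

Otherwise the Lie algebra contains a nonzero nilpotent element. It has the form
$$Z\xi=\lb\xi,\nn\rb e-\lb\xi,e\rb\nn,$$
with $\nn$ null and $e$ a unit vector orthogonal to $\nn$. Since $|Z\xi|=|\lb\xi,\nn\rb|$, it suffices to show that $|Z\xi|$ is bounded on $O(\ff)$.

Suppose that $\xi_i\in O(\ff)$ and $|Z\xi_i|\to\infty$. Choose $g_i$ with $g_i\xi_i=o$. Then $Z_i=g_iZg_i^{-1}/|Z\xi_i|$ has the same form, with $|\lb o,\nn_i\rb|=1$. After adding a multiple of $\nn_i$ to $e_i$, we also have $e_i\perp o$. Passing to a subsequence, $\nn_i$, $e_i$ and $Z_i$ converge to $\nn_\infty$, $e_\infty$ and $Z_\infty$, and $g_i\cdot\ff$ converges to some $\ff_\infty\in\mathfrak M$. By continuity, the flow of $Z_\infty$ preserves $\I_d(\ff_\infty)$.

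By Proposition~\ref{transfer}(1), at a point of $D(g_i\cdot\ff,o)$ lying over $b\in B$, the horizontal part of $Z_i$ has squared norm $\kappa(b)/|Z\xi_i|^2$. Every point of $D(\ff_\infty,o)$ is a limit of such points, so $Z_\infty$ is vertical on $D(\ff_\infty,o)$. But $Z_\infty$ is proportional to the gradient of $\lb\cdot,e_\infty\rb/\lb\cdot,\nn_\infty\rb$. This function is therefore constant on $D(\ff_\infty,o)$, and it vanishes at $o$. Thus $\lb\cdot,e_\infty\rb$ belongs to $\I_d(\ff_\infty)$. So does its derivative along $Z_\infty$, namely $\lb\cdot,\nn_\infty\rb$. This is impossible, as the latter does not vanish at $o$.
\end{proof}

%---------------------------------------------------------------------------------
\section{A maximum principle on holonomy orbits}\label{S:max}

A holonomy orbit in a limit need not be smooth, and it may have large codimension in its leaf. In this section, we show that it nevertheless contains enough curves to give a second derivative test.

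Fix $p\in\Hy^n$, let $\tilde L$ be the universal cover of its leaf, and identify $\Hor_p$ with $\R^q$. Let $s(X)$ be the number of distinct eigenvalues of $S_X$ on $W_X$; this is the rank of the family $A_X,S_XA_X,S_X^2A_X,\dots$. Call $X$ \emph{generic} if $s(X)$ and $\dim W_X$ are both maximal. Generic vectors form a dense open set, on which these eigenvalues $\mu_1(X)<\dots<\mu_s(X)$ are smooth. We call their gradients $\nabla\mu_\alpha(X)\in\Hor_p$ the \emph{curvature vectors} at $p$. There is at least one, unless $A$ vanishes at $p$.

\begin{prop}\label{max}
Let $(\ff,\bar p,\iota)$ be a framed limit over $p$, and let
$$K=\overline{D(\ff,\bar p)}\cap\bar\pi^{-1}(\pi(p)).$$
There is a skew bilinear map $\bar A:\Hor_p\times\Hor_p\to\bar\V_{\bar p}$, with $|\bar A_XY|=|A_XY|$, which has the following property. If a linear function $\lb a,\cdot\rb$ attains its maximum on $K$ at $\bar p$, then $a$ is orthogonal to the values of $\bar A$, and
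$$\lb a,\bar p+\iota\eta\rb\leq0\quad\text{ for every curvature vector $\eta$ at $p$.}$$
\end{prop}

We begin by constructing the curves in $\tilde L$. For generic $X$, let $w_\alpha=w_\alpha(X,Y)$ be the component of $A_XY$ in the $\mu_\alpha$-eigenspace of $S_X$. It is obtained by applying a Lagrange polynomial in $S_X$ to $A_XY$, so it depends smoothly on $X$ and on the point of $\tilde L$. For fixed $X$ these fields span $W_X$, and their inner products are constant on $\tilde L$. For large $\mu$,
\begin{equation}\label{resolvent}
(\mu-S_X)^{-1}A_XY=\sum_\beta\frac{w_\beta}{\mu-\mu_\beta}.
\end{equation}
Differentiating $S_Xw_\alpha=\mu_\alpha w_\alpha$ with respect to $X$ and pairing with $w_\alpha$ gives
\begin{equation}\label{hww}
h(w_\alpha,w_\alpha)=|w_\alpha|^2\,\nabla\mu_\alpha,\qquad\text{and so}\qquad\mu_\alpha=\lb\nabla\mu_\alpha,X\rb.
\end{equation}

\begin{lem}\label{curve}
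Fix $\alpha$ and $Y$, and write $w=w_\alpha$. Let $(\gamma(t),X(t))$ be an integral curve of the vector field $\Xi=(w,A_X^*w)$ on $\tilde L\times\{X\text{ generic}\}$. Then $X(t)$ does not depend on $\gamma(0)$, and
$$\gamma''=|w|^2\big(\gamma+\nabla\mu_\alpha(X)\big)+\tau,\qquad\text{with }\tau(t)\in W_{X(t)}.$$
\end{lem}

\begin{proof}
The components $\lb w,A_XY'\rb$ of $A_X^*w$ are constant on $\tilde L$, which gives the first claim. By Equation~\ref{hww}, it remains to show that $\lb\partial_\Xi w,v\rb=0$ whenever $v\in U_X$ and $S_Xv=\lambda v$.

For a large constant $\mu$, consider the $\R^{n,1}$-valued functions $\xi=\mu x+X$ and $e=Y+(\mu-S_X)^{-1}A_XY$ of $(x,X)$. By Equation~\ref{dX}, $\lb e,d\xi\rb$ is the differential of $\lb X,Y\rb$. It is therefore closed, so $\lb\partial_\Xi e,\partial_v\xi\rb=\lb\partial_ve,\partial_\Xi\xi\rb$. Since $\partial_v\xi=(\mu-\lambda)v$ and $\partial_\Xi\xi=(\mu-\mu_\alpha)w$, Equation~\ref{resolvent} turns this into
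$$\lb\partial_\Xi Y,v\rb+\sum_\beta\frac{\lb\partial_\Xi w_\beta,v\rb}{\mu-\mu_\beta}
=\frac{\mu-\mu_\alpha}{\mu-\lambda}\Big(\lb\partial_vY,w\rb+\sum_{\beta\neq\alpha}\frac{\lb\partial_vw_\beta,w\rb}{\mu-\mu_\beta}\Big).$$
We have used that $w_\beta\perp v$, and that $\mu_\beta$ and $|w|$ are constant on $\tilde L$. This is an identity of rational functions of $\mu$. The right side has no pole at $\mu_\alpha$, even if $\lambda=\mu_\alpha$. So the residue $\lb\partial_\Xi w,v\rb$ of the left side vanishes.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{max}]
Let $g_j,p_j,\iota_j$ define the framed limit. After passing to a subsequence, the O'Neill tensors of $g_j\F$ at $g_jp_j$ converge to a map $\bar A$ with $|\bar A_XY|=|A_XY|$.

We first express the fields $w_\alpha$ in a way which survives in the limit. Let $x$ be near $\bar p$, let $X,Y$ be horizontal vectors at $x$ of bounded length, and let $\lambda$ be large. Then $E_{\lambda x+X}$ is close to $E_x$. So there is a unique vertical vector $R_\lambda(x,X,Y)$ at $x$ such that
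$$Y+R_\lambda(x,X,Y)\in E_{\lambda x+X}.$$
This definition applies both to $g_j\F$ and to $\ff$. The maps $R_\lambda$ are uniformly Lipschitz, and they converge, because the projections do. For $g_j\F$, Equation~\ref{ruling} gives $R_\lambda=(\lambda-S_X)^{-1}A_XY$. Fix distinct large numbers $\lambda_1,\dots,\lambda_s$. Inverting the Cauchy matrix in Equation~\ref{resolvent}, we get
$$w_\alpha=\sum_ic_{\alpha i}R_{\lambda_i},$$
with coefficients which depend only on $X\in\R^q$, and do so smoothly.

Fix a generic $X(0)$, an index $\alpha$ and a vector $Y$. Let $\gamma_j$ be the curve of Lemma~\ref{curve} for $g_j\F$ which starts at $g_jp_j$. These curves are defined on a common interval about $0$. Along them, the basic fields and the fields $w_\beta$ are uniformly Lipschitz in $t$. A subsequence therefore converges in $C^1$ to a curve $\bar\gamma$ in $\bar\pi^{-1}(\pi(p))$, with $\bar\gamma(0)=\bar p$ and
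$$\bar\gamma'=\sum_ic_{\alpha i}R_{\lambda_i}(\bar\gamma,\bar X,\bar Y)$$
for certain bounded horizontal fields $\bar X,\bar Y$ along $\bar\gamma$.

We claim that $\bar\gamma$ lies in $K$. The closure of $D(\ff,\bar p)$ is a union of dual leaves, by the continuity of $\bar P$. Fix an auxiliary Euclidean inner product on $\R^{n,1}$. Let $x$ be a point of this closure nearest to $\bar\gamma(t)$, and let $\delta(t)$ be the squared distance. Let $X_x,Y_x$ be the projections of $\bar X(t),\bar Y(t)$ to $\bar\Hor_x$. The geodesics through $x$ in the directions $Y_x$ and $Y_x+R_{\lambda_i}(x,X_x,Y_x)$ lie in the horizontal planes at $x$ and at $\lambda_ix+X_x$, and hence in the dual leaf of $x$. So $\bar\gamma(t)-x$ is orthogonal, in the auxiliary product, to each $R_{\lambda_i}(x,X_x,Y_x)$. The Lipschitz bound now gives $|\delta'|\leq\mathrm{const}\cdot\delta$ almost everywhere. Since $\delta(0)=0$, the claim follows.

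If $\lb a,\cdot\rb$ is maximal on $K$ at $\bar p$, then $\lb a,\bar\gamma'(0)\rb=0$. In other words, for every $\alpha$ and $Y$, the value of $\lb a,w_\alpha(X(0),Y)\rb$ at $g_jp_j$ tends to zero. Summing over $\alpha$, and using the density of generic vectors, shows that $a$ is orthogonal to the values of $\bar A$.

Finally, take $Y$ with $w=w_\alpha(X(0),Y)\neq0$, and let $\eta=\nabla\mu_\alpha(X(0))$. Choose a basis of $W_{X(0)}$ among the fields $w_\beta(X(0),Y')$. Since $X(0)$ is generic, the corresponding fields form a basis of $W_{X(t)}$ for small $t$, with a Gram matrix which is independent of $j$. The term $\tau$ of Lemma~\ref{curve} is uniformly bounded, so it has bounded coefficients in this basis. Therefore, as $j\to\infty$,
$$\lb a,\gamma_j''(t)\rb=|w|^2\lb a,\bar p+\iota\eta\rb+O(|t|)+o(1).$$
Integrate twice and pass to the limit. Since $\lb a,\bar\gamma\rb$ has a maximum at $0$, we conclude that $\lb a,\bar p+\iota\eta\rb\leq0$.
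\end{proof}

%---------------------------------------------------------------------------------
\section{The classification of Riemannian foliations of hyperbolic space}\label{S:class}

In this section, we finish the proof of Theorem~\ref{classify}. We will use the Euclidean classification in the following form:

\begin{theorem}[\cite{GW1},\cite{GW2},\cite{FGLT},\cite{SW}]\label{euclid}
Every Riemannian foliation of a Euclidean space is congruent to the orbit foliation of an action $v\cdot(y,z)=(y+v,\phi(v)z)$ of $\R^k$ on $\R^k\times\R^r$, where $\phi:\R^k\to SO(r)$ is a homomorphism.
\end{theorem}

We also need an elementary estimate. Suppose that $\log u$ is $1$-Lipschitz on $\Hy^n$, and that $u(c(t))\leq e^{-t}u(p)$ for $t\geq 0$ along the unit-speed ray $c(t)=\exp_p(tX)$. Letting $t\to\infty$ in $u(x)\leq u(c(t))e^{d(c(t),x)}$ gives
\begin{equation}\label{above}
u(x)\leq\ell_p(x):=-u(p)\lb p+X,x\rb\qquad\text{for all }x\in\Hy^n.
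\end{equation}

\begin{lem}\label{horo}
If $\F$ has a horofunction $u$, then $\F$ is defined by a core.
\end{lem}

\begin{proof}
The gradient lines of $\log u$ are unit-speed geodesics, so~\ref{above} holds at every $p$, with $X=-\nabla\log u$. The equation $(u\circ c)''=u\circ c$ gives equality on the horizontal plane at $p$. Extend $u$ to $\C$, homogeneously of degree one. Since $u$ touches the linear function $\ell_p$ along the horizontal plane, $du$ is constant there. Thus $E_p$ lies in the kernel of the Hessian of $u$.

By~\cite[Lemma 2]{HN}, if the Hessian of a smooth function on a convex domain has maximal rank at a point, then the differential and the rank of the Hessian are constant on the entire intersection of the domain with the affine subspace through this point parallel to the kernel. This yields a complete totally geodesic subspace $M\subset\Hy^n$ which is everywhere tangent to $\Hor$, and on which $u$ equals a single function $\ell_p$.

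The foliation $\F$ restricts to a Riemannian foliation of $M$, and then of the horosphere $M\cap\{u=1\}$, to which we apply Theorem~\ref{euclid}. Let $\nu$ be the inward unit normal of the horosphere in $M$. Along $\R^k\times\{0\}$, the basic fields satisfy $\partial_vX=d\phi(v)X-\lb\nu,X\rb v$, where we set $d\phi(v)\nu=0$. The values of $A$ are tangent to $M$, and hence to $\R^k$. Let $T_i$ be an orthonormal basis of $(\ker d\phi)^\perp$. Then Lemma~\ref{point} applies, with $J_i=d\phi(T_i)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{classify}]
By Lemma~\ref{point}, we may assume that $A$ vanishes nowhere. Choose $\ff=(\bar P,\bar\pi)$ as in Proposition~\ref{confined}, and let $D=D(\ff,o)$.

In the \emph{horoball case}, let $\varphi=\lb a,\cdot\rb$ be a positive linear function, with $a$ null, which is bounded on $O(\ff)$, and put $\epsilon=0$. In the \emph{geodesic case}, let $\Pi\subset\R^{n,1}$ be the plane spanned by the geodesic, let $\varphi$ be the maximum of $\lb a,\cdot\rb$ over all unit vectors $a\perp\Pi$, and put $\epsilon=1$. Thus $\log\varphi$ is a Busemann function in the first case, and $\sinh^{-1}\varphi$ is the distance to the geodesic in the second. Define
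$$f(b)=\sup\{\varphi(x):x\in D,\ \bar\pi(x)=b\},\qquad u=f\circ\pi.$$
Joining fibers by horizontal segments shows that $f$ is finite, and that $\log f$ (respectively $\sinh^{-1}f$) is $1$-Lipschitz.

The supremum need not be attained, so we allow further limits. A \emph{support} at $p$ consists of a framed limit $(\ff_1,\bar p,\iota)$ over $p$, with $\ff_1=(\bar P_1,\bar\pi_1)$, and a vector $a$, such that
$$\lb a,a\rb=\epsilon\qquad\text{and}\qquad\lb a,\cdot\rb\leq f\circ\bar\pi_1\ \text{ on }D(\ff_1,\bar p).$$
It is \emph{exact} if $\lb a,\bar p\rb=u(p)$. If a sequence of supports at $p$ has $\lb a,\bar p\rb\to u(p)$, then after moving $\bar p$ to $o$ by isometries, it subconverges to an exact support. Such sequences exist by the definition of $f$ and Lemma~\ref{limits}(2). For an exact support and a unit vector $X\in\Hor_p$, Lemma~\ref{limits}(3) gives
\begin{equation}\label{support}
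u(\exp tX)\geq u(p)\cosh t+\lb a,\iota X\rb\sinh t\qquad\text{for all }t\in\R.
\end{equation}
Since $u\geq0$, it follows that the maximum of $u$ on a horizontal segment is attained at an endpoint.

\emph{Suppose that $u$ has a minimum, at a point $p$.} Let $\eta$ be a curvature vector at $p$, write $\eta=|\eta|X$ with $|X|=1$, and let $c(t)=\exp(tX)$. For $t>0$, take an exact support at $c(t)$. Apply~\ref{support} in the direction of $p$. Since $u(p)\leq u(c(t))$, we get $\lb a,\iota c'(t)\rb\geq0$. Slide this support back to $p$ using Lemma~\ref{limits}(3), and let $t\to0$. We obtain an exact support at $p$ with $\lb a,\iota\eta\rb\geq0$. Proposition~\ref{max} then gives
$$u(p)\leq\lb a,\bar p+\iota\eta\rb\leq0.$$

Hence we are in the geodesic case, and $\overline D\cap\bar\pi^{-1}(\pi(p))\subset\Pi$. Choose a framed limit $(\ff,\bar p,\iota)$ over $p$ with $\bar p\in D$. Proposition~\ref{max} now applies to every $a\perp\Pi$. It shows that the values of $\bar A$, and the vectors $\iota\eta$ for all curvature vectors $\eta$, lie in the tangent line of the geodesic at $\bar p$. Consequently $|A_XY|=|\lb JX,Y\rb|$ at $p$, for some skew $J\neq0$. This tangent line is vertical because $\bar A\neq0$, so every curvature vector vanishes. By Equation~\ref{hww}, $S_XA_XY=0$ for generic $X$, and hence for all $X$. Lemma~\ref{point} applies, with $l=1$ and $\nu=0$.

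\emph{Suppose that $u$ has no minimum.} Then every nonempty sublevel set of $f$ is unbounded. Given $p$, take horizontal segments from $p$ to fibers $\pi^{-1}(b_i)$, where $b_i\to\infty$ and $f(b_i)\leq u(p)$. They subconverge to a unit-speed horizontal ray $c(t)=\exp(tX)$ on which $u$ is bounded.

In the geodesic case, we lift these rays to $D$ using Lemma~\ref{limits}. From each $x\in D$ we get a horizontal ray which is asymptotic to one end of the geodesic. So $\bar E_x$ contains one of two fixed null vectors $\nn_\pm$ spanning $\Pi$. That is, at each point of $\Gamma$, one of the polynomial maps $(1-\bar P)\nn_\pm$ vanishes. Since $\I$ is prime, one of them vanishes identically. By Proposition~\ref{transfer}(2), $\F$ has a horofunction.

In the horoball case, take an exact support at $p$. Since $u$ is bounded on the ray,~\ref{support} forces $\lb a,\iota X\rb\leq-u(p)$. The component of the null vector $a$ tangent to $\Hy^n$ at $\bar p$ has length $u(p)$, so it equals $-u(p)\iota X$. Now~\ref{support} says that $u\geq\ell_p$ on the horizontal plane at $p$. The same conclusion at $c(t)$ gives $u(p)\geq e^tu(c(t))$, so~\ref{above} holds as well. Thus $u=\ell_p$ on the horizontal plane at $p$. This plane is a local transversal and $p$ was arbitrary, so $u$ is smooth and is a horofunction.

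In both cases, Lemma~\ref{horo} completes the proof.
\end{proof}

%---------------------------------------------------------------------------------
\section{Factoring through a flat submersion}

In this section, we prove Theorem~\ref{factor}. We keep the notation from the proof of Theorem~\ref{dual}.

\begin{proof}[Proof of Theorem~\ref{factor}]
We first show that each $\omega_i$ vanishes. Suppose that $\nu=0$ and that $J_1$ has rank at least four. Choose orthonormal bases $X_1,X_2$ and $X_3,X_4$ of two orthogonal $J_1$-invariant planes on which $J_1\neq0$. By Equation~\ref{ricci}, $\omega_1$ is a multiple of $[S_{X_1},S_{X_2}]$, which commutes with $S_{X_3}$. It is also a multiple of $[S_{X_3},S_{X_4}]$. Hence $\operatorname{tr}(\omega_1^2)=0$, and so $\omega_1=0$.

Suppose that $|\nu|=1$, and let $Q=1-S_\nu$. By Equation~\ref{ricci}, $Q$ commutes with every $S_X$, and hence with every $\omega_i$. We have $\partial_v(p+\nu)=Qv$ and $QT_i=0$, so the form $\lb d(p+\nu),T_i\rb$ vanishes. Its exterior derivative gives $QC_i=C_i^*Q$, which means $[C_i,Q]=\omega_iQ$. The diagonal blocks of $[C_i,Q]$ with respect to the eigenspaces of $Q$ are zero, so $\omega_iQ=0$. For $v\in\ker Q$, the bound $|h(v,v)|\leq|v|^2$ forces $h(v,v)=|v|^2\nu$. Thus every $S_X$ is scalar on $\ker Q$, and $\omega_i$ vanishes there as well.

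The core is simply connected, since $L\times\R^q\cong\Hy^n$, so $\theta^i=dt_i$ for functions $t_i$ on $L$. Let $L_0$ be their common zero set. The action of $\R^l$ identifies $L$ with $L_0\times\R^l$, and so $(p,\xi)\mapsto F_p\xi$ is a diffeomorphism $L_0\times\Hy^m\to\Hy^n$. For $v$ tangent to $L_0$, we have
$$\lb\nabla_vT_i,T_j\rb=\lb\nabla_{T_j}T_i,v\rb=0,\qquad h(T_i,v)=0,\qquad\nabla_v^\perp X=0.$$
Hence the image of $\partial_vF$ is orthogonal to the image of $F$. The projection to $\Hy^m$ is therefore a flat Riemannian submersion, and the leaves of $\F$ are the preimages of the $G$-orbits.
\end{proof}

%---------------------------------------------------------------------------------
\section{An example which does not factor}

In this section, we prove Proposition~\ref{exotic}. Let $\mathbf j=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ and fix $\varkappa\neq0$. We will construct a core in $\Hy^5$ with $l=1$, $J_1=\varkappa\mathbf j$ and $\nu=0$, for which $\theta=\theta^1$ is not closed. The idea is to impose a one-parameter symmetry, which reduces Definition~\ref{D:core} to an ordinary differential equation with a free control.

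Write $\R^{5,1}=\R^{3,1}\oplus\R^2$ and $\R^{3,1}=\R^{1,1}\oplus\R^2$. Consider elements of $\mathfrak{so}(5,1)$ of the form
$$M=\begin{pmatrix}\Lambda&-Z\\Z^*&\varphi\mathbf j\end{pmatrix},\qquad
\Omega=\begin{pmatrix}0&-W\\W^*&0\end{pmatrix},$$
where $*$ denotes the adjoint for the Lorentz product, and
$$\Lambda=\begin{pmatrix}0&b\\b&0\end{pmatrix}\oplus c\,\mathbf j,\quad
Z=\begin{pmatrix}Z_+\\Z_-\end{pmatrix},\quad
W=\begin{pmatrix}Z_+K\\Z_-K^T\end{pmatrix},\quad
K=\begin{pmatrix}1&s-k\\s+k&-1\end{pmatrix}.$$
Here $Z_\pm$ are $2\times2$ matrices, all entries depend on a variable $\tau$, and $s,k$ are the controls. The equation $M'=[M,\Omega]$ preserves this form of $M$, and reads
\begin{equation}\label{ode}
\begin{gathered}
b'=-2k\det Z_+,\qquad c'=-2k\det Z_-,\\
Z'=\Lambda W-\varphi W\mathbf j,\qquad\varphi'\mathbf j=W^*Z-Z^*W.
\end{gathered}
\end{equation}
In particular, $(c-\varkappa b)'=-2k\Delta$, where $\Delta=\det Z_--\varkappa\det Z_+$. At $\tau=0$, take
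$$b=\varphi=0,\qquad c=1,\qquad Z_+=\begin{pmatrix}1&1\\0&2\varepsilon^2/\varkappa\end{pmatrix},\qquad Z_-=\begin{pmatrix}\varepsilon&0\\0&2\varepsilon\end{pmatrix},$$
with $\varepsilon>0$ so small that the columns $Z^1,Z^2\in\R^{3,1}$ of $Z$ are future timelike. At this state, $\Delta=0$ and $\Delta'=\varepsilon^2(5k-3s)$. So for nearby states, the equation $\Delta'=0$ has a smooth solution $s=s_0(M,k)$, with $s_0(M(0),0)=0$.

Let $k(\tau)$ be a small nonzero bump function supported in a short interval $(-\delta,\delta)$. Let $s=\chi(\tau)s_0(M,k)$, where the cutoff $\chi$ equals one on $[-\delta,\delta]$ and is supported in $(-2\delta,2\delta)$. Let $I$ be the maximal interval on which the resulting solution of~\ref{ode} exists. Then $\Delta=0$ on $[-\delta,\delta]$, so
\begin{equation}\label{pitch}
c-\varkappa b=1\ \text{ on }I,\qquad\text{while $b$ is not constant.}
\end{equation}

For $\xi\in\R^{3,1}$, define the $\R^2$-valued form $\beta(\xi)=Z^*\xi\,dt+W^*\xi\,d\tau$ on $\R\times I$. We claim that $\beta(\xi)$ is invertible whenever $\xi\neq0$ is timelike or null. Where $s=k=0$, we have
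$$\beta(\xi)=\big(\lb Z^1,\xi\rb(dt+d\tau),\ \lb Z^2,\xi\rb(dt-d\tau)\big),$$
$$\varphi'=-2\lb Z^1,Z^2\rb,\qquad-\lb Z^i,Z^i\rb'=\varphi\varphi'.$$
If $\delta$ and $k$ are small, then on $[-2\delta,2\delta]$ the state stays near $M(0)$ and the controls stay near zero. By compactness, the claim holds on this interval, and also $\varphi'>0$ there. So $\varphi(-2\delta)<0<\varphi(2\delta)$. Outside this interval, the equations above show that $\varphi^2$ and $-\lb Z^i,Z^i\rb$ increase with $|\tau|$ as long as $Z^1,Z^2$ are future timelike. They therefore remain future timelike, which proves the claim. Moreover,
\begin{equation}\label{growth}
-\lb Z^i,Z^i\rb\geq\varepsilon_0(1+\varphi^2)
\end{equation}
for some $\varepsilon_0>0$. The integral of $1+|\varphi|$ diverges at both ends of $I$. Otherwise the linear equation for $Z$ would keep $Z$, and then $\varphi$, bounded up to a finite end of $I$, contradicting maximality.

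Since $M'=[M,\Omega]$, there is a map $g:\R\times I\to\Iso$ with $g^{-1}dg=M\,dt+\Omega\,d\tau$. Let $p_r=(\cosh r,\sinh r)\in\R^{1,1}$, and define $L$ by
$$(t,\tau,r)\mapsto g(t,\tau)\,p_r\in\Hy^5.$$
For $X$ in the summand $\R^2\subset\R^{3,1}$, we have
$$g^{-1}d(gp_r)=\theta\,\frac{dp_r}{dr}+\beta(p_r),\qquad g^{-1}d(gX)=c\,dt\;\mathbf jX+\beta(X),$$
where $\theta=dr+b\,dt$. So $L$ is immersed, the fields $gX$ trivialize its normal bundle, and $T=\partial/\partial r$ is a unit field which is dual to $\theta$ and satisfies $h(T,\cdot)=0$. On $T^\perp$, the operator $\mu-S_X$ corresponds to $\beta(\mu p_r+X)\beta(p_r)^{-1}$, which is invertible for $|\mu|>|X|$. Hence $|h(v,v)|\leq|v|^2$.

The induced metric is $\theta^2+|\beta(p_r)|^2$. By~\ref{growth} and the reverse Cauchy--Schwarz inequality (and by compactness when $|\tau|\leq2\delta$), it dominates $\theta^2+\varepsilon_1(1+\varphi^2)(dt^2+d\tau^2)$ for some $\varepsilon_1>0$. It is therefore complete. Finally, rotate the normal frame through the angle $\varkappa r-t$. By Equation~\ref{pitch}, the normal connection form changes from $c\,dt$ to $\varkappa\theta$. Thus $L$ is a core of the required type, and Theorem~\ref{dual} provides a Riemannian submersion $\Hy^5\to\Hy^3/G$.

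The form $d\theta=b'\,d\tau\wedge dt$ vanishes on part of $L$ but not on all of it. Since $A$ determines $\theta$ up to sign, the foliation is not homogeneous. Suppose that it were the pull-back of a foliation by a flat Riemannian submersion onto a hyperbolic space of dimension at most four. The three-dimensional dual leaves would map isometrically onto the dual leaves below. The distribution orthogonal to the latter has rank at most one, so its preimage would be integrable. But along $L$ this preimage is $\ker\theta$, and $\theta\wedge d\theta$ is not identically zero. This proves Proposition~\ref{exotic}.

%---------------------------------------------------------------------------------
\end{document}
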